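\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\termdef}[1]{\textbf{#1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\dr}{\mathbf{dr}}
\newcommand{\hgt}{\mathbf{ht}}
\newcommand{\fam}{\mathcal{F}}

\begin{document}

\title{Minor-Free Graphs and Approximation Schemes\\ for Pathwidth and Cutwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pathwidth and cutwidth measure how well a graph can be laid out on a line.
In general graphs, both are NP-hard to approximate within any constant factor.
In planar graphs they are NP-hard to compute exactly, and the published
approximation ratios grow with the input. We consider graphs that exclude a
fixed minor, which include the planar graphs. We show that for these graphs,
and for every fixed $\ep>0$, both parameters can be approximated within a
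factor $1+\ep$ in deterministic quasi-polynomial time.
\end{abstract}

\section{Introduction}

Linear layouts of graphs are used in circuit design, in graph searching, and
in dynamic programming algorithms that read a graph one vertex at a time. In
each case the vertices are ordered, and one pays for the connections between
a prefix of the order and the rest of the graph. The \termdef{cutwidth} of a
graph is the least $k$ for which there is an order with at most $k$ edges
leaving each prefix. If we count instead the vertices of the prefix that have
a neighbor outside it, we obtain the \termdef{pathwidth} of Robertson and
Seymour \cite{RS83,Kin92}.

Monien and Sudborough \cite{MS88} proved that both parameters are NP-hard to
compute, even for planar graphs of maximum degree three. Without planarity
much more is now known: Bonnet \cite{Bon26} has shown that every constant
approximation ratio is NP-hard to achieve on cubic graphs. The
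approximability of the planar case has remained open. This is in contrast
with treewidth, which can be approximated within essentially $3/2$ on planar
graphs \cite{ST94}.

The difficulty is that good separators do not directly give a good layout. In
a tree decomposition, the pieces left by a separator are handled
independently. On a line they compete for room. A piece that is weakly
attached but internally wide can only be placed where few other edges pass,
and the edges that attach it must then be carried to that place. When there
are many such pieces, deciding which go before a crowded region and which go
after it is a balanced partition problem, and these problems are nested
inside one another.

In this article we give a \termdef{quasi-polynomial time approximation
scheme} for both parameters, on every class of graphs that excludes a minor.
For fixed $h$ and small fixed $\ep>0$, our algorithm takes a $K_h$-minor-free
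graph of size $n$ and returns a layout of width at most $1+\ep$ times the
optimum, in time
\begin{equation}
2^{(\log n)^{O(\ep^{-1}\log \ep^{-1})}} \; . \label{eq:time}
\end{equation}
In particular, neither problem is APX-hard on planar graphs, unless all of NP
can be decided in quasi-polynomial time.

The algorithm separates a strongly connected core, which has few cheap cuts,
from many weakly attached parts. It sorts the contents of the parts into
$O(\ep^{-1}\log\log n)$ levels, according to the room they need. The main
step shows, by submodularity, that a long stretch of a layout is controlled
by polylogarithmically many of its cuts. If these are replaced by any other
cuts of about the same cost, subject to simple agreement constraints, then
the rest of the stretch can be repaired. Such replacements can be computed by
rounding a linear program along separators. We thus obtain a quasi-polynomial
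family of cuts, in which we look for a path.

\paragraph*{Relation with previous work}
Recursive separation gives ratio $O(\log^2 n)$ for cutwidth \cite{LR99} and
for pathwidth \cite{BGHK95}. The constant-factor separators of Feige,
Hajiaghayi and Lee \cite{FHL08} improve this to $O(\log n)$ for the pathwidth
of minor-free graphs. For general graphs, Bansal, Katzelnick and Schwartz
\cite{BKS24} obtained ratio $\log^{1+o(1)} n$ for both problems, and Anand
\cite{Ana26} recently obtained $O(\log n)$. Groenland et al.\ \cite{GJNW23}
approximate pathwidth within $O(t\sqrt{\log t})$ on graphs of treewidth $t$.
We know of no published algorithm with a constant ratio for either problem on
all planar graphs, even in quasi-polynomial time. The closest approximation
scheme is the bicriteria scheme of Fox, Klein and Mozes \cite{FKM15} for
planar bisection, which optimizes a single cut.

Several of our ingredients come from earlier work. The hierarchy of
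Section~\ref{sec:tree} is a version of R\"acke's decomposition \cite{Rac02}.
We follow the construction of Bienkowski, Korzeniowski and R\"acke
\cite{BKR03} for graphs, and add the counting arguments needed for
hypergraphs. Placing subtrees at the low points of a layout is a theme of
Yannakakis's algorithm for trees \cite{Yan85}. The properties of constrained
minima used in Section~\ref{ssec:drift} go back to Topkis \cite{Top78}.

\section{Preliminaries}
\label{sec:prel}

We treat cutwidth and pathwidth together, as special cases of a layout
problem for hypergraphs. This section defines that problem and lists the
known results that we need. We write $[m]=\{1,\dots,m\}$ and
$[m]_0=[m]\cup\{0\}$, and $\sd$ denotes symmetric difference. Two sets
\termdef{agree} on $W$ if they have the same intersection with $W$. We fix an
integer $h\ge4$ and a rational $0<\ep\le 1/10$. Hidden constants may depend
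on $h$, and inputs are assumed to be large in terms of $h$ and $\ep$.

\subsection{Hypergraphs and Layouts}

A \termdef{hypergraph} $H=(V,E)$ has a set $V$ of \termdef{points} and a
multiset $E$ of nonempty subsets of $V$, called \termdef{nets}. Let
$n=|V|+|E|$. The \termdef{incidence graph} of $H$ joins each net to its
points. Throughout, we assume that this graph is connected and
$K_h$-minor-free.

A set $S$ \termdef{cuts} a net if the net has points both inside and outside
$S$. Let $f(S)$ be the number of nets cut by $S$. The function $f$ is
submodular. Moreover, a net cut by the union, intersection, difference or
symmetric difference of two sets is cut by one of the two.

The \termdef{width} of an ordering of $V$ is the maximum of $f$ over its
prefixes, and the width of $H$ is the least width of an ordering. A
\termdef{walk} is a sequence of sets in which consecutive sets differ in at
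most one element. The following is the uncrossing argument of Bienstock and
Seymour \cite{BS91}.

\begin{lemma}\label{lem:mono}
A walk from $\emptyset$ to $V$ on which $f\le w$ can be turned into an
ordering of width at most $w$, in time polynomial in $n$ and in its length.
\end{lemma}

\begin{proof}
Let the walk be $S_0,\dots,S_m$, and suppose that $S_i\not\subseteq S_{i+1}$.
If $f(S_i\cap S_{i+1})\le f(S_i)$, replace $S_i$ by $S_i\cap S_{i+1}$.
Otherwise $f(S_i\cup S_{i+1})<f(S_{i+1})$, and we replace $S_{i+1}$ by
$S_i\cup S_{i+1}$. Both operations preserve the two ends, the bound $w$, and
the property that $|S_{j+1}\setminus S_j|\le1$ for all $j$. The pair
$(\sum_j f(S_j),\sum_j|S_j|)$ decreases lexicographically, so we reach a
chain after polynomially many operations.
\end{proof}

\subsection{Cuts and Separators}

We use three known results.
\begin{enumerate}
\item[(R1)] There is an integer $c=c(h)\ge1$ such that every simple
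$K_h$-minor-free graph with $p$ vertices has at most $cp$ edges \cite{Mad67}.
\item[(R2)] Given a hypergraph with nonnegative weights $\pi$ on its points,
one can find in polynomial time a set $S$ whose \termdef{quotient}
$f(S)/\min\{\pi(S),\pi(V\setminus S)\}$ is within a factor $O(\log n)$ of the
minimum \cite{LR99}. Only sets with a positive denominator are considered.
(This is a directed cut problem: represent a net by an arc of capacity one,
with arcs of infinite capacity from its points to the tail and from the head
to its points.)
\item[(R3)] In a $K_h$-minor-free graph with $p\ge2$ vertices and maximum
degree at most $D$, one can find in polynomial time $O(\sqrt{Dp})$ edges
whose removal leaves components of at most $p/2$ vertices \cite{JLS22}.
\end{enumerate}

\section{Cluster Trees}
\label{sec:tree}

In this section we organize the points into a tree of clusters, and we extend
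each net along this tree. The extended hypergraph has a simple recursive
structure, and its width exceeds that of $H$ by only a polylogarithmic
factor. We can therefore add it to $H$ with a small weight.

\subsection{Connected Sets}

For $C\subseteq V$, the \termdef{boundary} $\partial C$ is the set of nets
cut by $C$, and $f_C(S)$ is the number of nets that meet both $C\cap S$ and
$C\setminus S$. For a set $Z$ of nets, $Z[A]$ is the number of nets of $Z$
that meet $A$.

Consider the subgraph of the incidence graph induced by $C$ and by the nets
contained in $C$. The point sets of its components are the
\termdef{components} of $C$, and $C$ is \termdef{connected} if there is only
one.

\begin{lemma}\label{lem:sparse}
Let $C_1,\dots,C_r$ be disjoint connected subsets of $C$. For every set $Z$
of nets and every set $S$ of points,
\[
\sum_i|Z\cap\partial C_i|\le c\,(r+|Z|)
\qquad\text{and}\qquad
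\sum_i f_{C_i}(S)\le 3c\,f_C(S)\;.
\]
\end{lemma}

\begin{proof}
Contract each $C_i$, together with the nets it contains, to one vertex. No
net of any $\partial C_j$ is contracted, so (R1) gives the first bound.

For the second, discard the sets with $f_{C_i}(S)=0$, and let $Z$ consist of
the nets counted by $f_C(S)$. Each remaining $C_i$ is connected and has
points on both sides of $S$, so it contains a net of $Z$. Hence $r\le|Z|$. A
net counted by $f_{C_i}(S)$ belongs to $Z$, and it is contained in $C_i$ or
belongs to $\partial C_i$. The sum is thus at most $|Z|+2c|Z|$.
\end{proof}

We also need a version of (R2) with a constraint on size.

\begin{lemma}\label{lem:ratio}
There is an integer $\kappa=O(\log n)$ with the following property. Given
$C\subseteq V$, a set $Z$ of nets, $\gamma\in\{1/4,1/16\}$ and $r\ge1$, we
can in polynomial time either find a nonempty $A\subseteq C$ with
$|A|\le(1-\gamma)|C|$ and $Z[A]\ge r f_C(A)$, or correctly conclude that
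$Z[A]\le\kappa r f_C(A)$ for all $A\subseteq C$ with $|A|\le(1-2\gamma)|C|$.
\end{lemma}

\begin{proof}
Assign each net of $Z$ that meets $C$ to one of its points in $C$, and let
$\tau(A)$ count the nets assigned to points of $A$. Then
$\tau(A)\le Z[A]\le\tau(A)+f_C(A)$. Suppose that $A_0$ violates the second
conclusion. Then $u=\tau(A_0)>(\kappa-1)rf_C(A_0)$. We try every $u\in[n]$,
and show that the correct value yields a set $A$.

Let $\pi(v)=\tau(v)+u/|C|$ and start with $Q=\emptyset$. While $\tau(Q)<u/2$
and $|Q|<\gamma|C|$, apply (R2) to $f_C$, with weight $\pi$ outside $Q$ and
weight zero on $Q$. Both $A_0$ and $C\setminus A_0$ have weight at least
$\gamma u$, so the minimum quotient is at most $1/(\gamma(\kappa-1)r)$. For a
suitable $\kappa$ we therefore obtain a bipartition of $C$ with quotient at
most $1/(3r)$. Add to $Q$ a side with at most $|C|/2$ points.

The set $Q$ grows at each iteration. At the end,
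$|Q|\le(\gamma+\frac12)|C|\le(1-\gamma)|C|$ and
\[
f_C(Q)\le\frac{\pi(Q)}{3r}\le\frac{\tau(Q)+u}{3r}\;.
\]
If $\tau(Q)\ge u/2$, take $A=Q$. Otherwise $|Q|\ge\gamma|C|$,
$f_C(Q)\le u/(2r)$ and $\tau(C\setminus Q)>u/2$, so we take $A=C\setminus Q$.
\end{proof}

\subsection{Construction of the Tree}

Let $\ell=1+\lceil\log_{16/15}n\rceil$ and $a=2c\ell\kappa$. A connected set
$C$ is \termdef{firm} if $(\partial C)[A]\le a f_C(A)$ for every
$A\subseteq C$ with $|A|\le\frac78|C|$. Singletons are firm, and so is $V$.
The \termdef{border} of a partition of a set of points is the union of the
boundaries of its classes.

\begin{lemma}\label{lem:firm}
Every $C\subseteq V$ can be partitioned in polynomial time into firm sets,
with a border of at most $2|\partial C|$ nets.
\end{lemma}

\begin{proof}
Start with the partition into components, whose border is $\partial C$. Apply
Lemma~\ref{lem:ratio} to a class $P$, with the nets $\partial P$,
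$\gamma=1/16$ and $r=2c\ell$. If it returns a set $A$, split $P$ into the
components of $A$ and those of $P\setminus A$. When no class is split any
more, all classes are firm.

Let $Z$ be the final border. The nets that enter the border at a split are
those contained in $P$ and cut by $A$. Their number is at most
$f_P(A)\le(\partial P)[A]/(2c\ell)$. Any two of the sets $A$ are disjoint or
nested, and nested ones shrink by a factor $15/16$. So the splits fall into
at most $\ell$ layers, with disjoint sets $A$ in each layer.

Fix a layer. Since $P$ is connected, each component of $A$ meets a net that
enters the border at this split. Contract the component, with the nets it
contains, into such a net. Doing so for all splits of the layer gives a minor
of the incidence graph on a subset of $Z$. In this minor, each net of
$\partial P$ that meets $A$ is adjacent to a net that enters the border at
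this split. These edges are all distinct, because the end that entered the
border later identifies the split. By (R1), the sum of $(\partial P)[A]$ over
the layer is at most $c|Z|$. Summing over the layers, we get
$|Z|\le|\partial C|+|Z|/2$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $a'=20a^2c\kappa$. Every firm set $C$ with $|C|\ge2$ can be partitioned
in polynomial time into firm sets of size at most $\frac78|C|$, with a border
$Z$ such that $Z[A]\le a'f_C(A)$ for all $A\subseteq C$ with $|A|\le|C|/2$.
\end{lemma}

\begin{proof}
Start with singletons. Apply Lemma~\ref{lem:ratio} to $C$ and the current
border $Z$, with $\gamma=1/4$ and $r=20a^2c$. It suffices to show that we can
decrease $|Z|$ whenever a set $A$ is returned. Let $x=f_C(A)$, which is
positive because $C$ is connected.

Let $A^*$ be the union of the classes $P$ with $|A\cap P|>\frac78|P|$. Then
$|A^*|\le\frac87\cdot\frac34|C|\le\frac78|C|$. For every class $P$, the set
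$P\cap(A\sd A^*)$ has at most $\frac78|P|$ points, and every net of $Z$ that
meets $P$ belongs to $\partial P$. Firmness and Lemma~\ref{lem:sparse} give
\[
Z[A\sd A^*]\le a\sum_P f_P(A)\le 3acx\;.
\]
Hence $Z[A^*]\ge17a^2cx$. A net counted by $f_C(A^*)$ belongs to $Z$, and it
meets $A\sd A^*$ or is counted by $f_C(A)$. So $f_C(A^*)\le4acx$. Since $C$
is firm, $|\partial A^*|\le(1+a)f_C(A^*)\le8a^2cx$.

Replace the classes inside $A^*$ by the partition of $A^*$ from
Lemma~\ref{lem:firm}. Now at most $16a^2cx$ nets of the border meet $A^*$,
and the remaining nets of the border are unchanged.
\end{proof}

Applying Lemma~\ref{lem:split} recursively, starting with $V$, we obtain a
rooted tree $T$ whose nodes are connected sets. Let $N$ be its set of nodes,
and identify its leaves with the points. Fix an integer $d=O(\log n)$ such
that $T$ has at most $d$ levels and $\max\{n,|N|\}<2^d$.

\subsection{Extended Nets}

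For a net $e$, the \termdef{extended net} $\hat e$ is the node set of the
smallest subtree of $T$ that contains $e$. For $S\subseteq N$, let $t(S)$ be
the number of extended nets cut by $S$. Let $\alpha=2(1+3a'cd)=O(\log^6n)$.

\begin{lemma}\label{lem:extend}
If $H$ has width at most $k$, then $N$ has an ordering in which every prefix
$S$ satisfies $f(S\cap V)\le k$ and $t(S)\le\alpha k$.
\end{lemma}

\begin{proof}
For $S\subseteq V$ let $\hat S=\{C\in N:|C\cap S|>|C|/2\}$, so that
$\hat S\cap V=S$. Suppose that $\hat S$ cuts $\hat e$ but $S$ does not cut
$e$. Then some internal node $C\in\hat e$ lies on the side opposite to $e$.
So $e$ meets $C\setminus S$ if $C\in\hat S$, and it meets $C\cap S$
otherwise. In both cases this set has at most $|C|/2$ points. Moreover $e$ is
not contained in a child of $C$, so it belongs to the border of the partition
of $C$. By Lemma~\ref{lem:split}, the node $C$ accounts for at most
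$a'f_C(S)$ such nets. Applying Lemma~\ref{lem:sparse} to each level of $T$,
we get $t(\hat S)\le(1+3a'cd)f(S)$.

The prefixes $S$ of an optimal ordering of $V$ give a chain of sets $\hat S$
from $\emptyset$ to $N$. Refine it to an ordering. Between consecutive sets
of the chain only one point changes side. If $|e|\ge2$ and neither of the two
sets cuts $\hat e$, then no node of $\hat e$ changes side, and no set in
between cuts $\hat e$. If $|e|=1$, then $\hat e$ is never cut.
\end{proof}

Let $\rho=\ep/\alpha$, and define the \termdef{cost} of $S\subseteq N$ as
\[
F(S)=f(S\cap V)+\rho\,t(S)\;.
\]
From now on we work with subsets of $N$, and ``cuts'' and ``meets'' refer to
extended nets. A net contributes at most $2$ to $F(S)$, and it contributes
nothing unless it is cut. The function $F$ is submodular, $t\le F/\rho$, and
$F(S\circ S')\le F(S)+F(S')$ holds net by net for
$\circ\in\{\cup,\cap,\setminus,\sd\}$. The cost of a walk or of an ordering
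is the largest cost of its sets or prefixes. By Lemma~\ref{lem:extend}, if
$H$ has width at most $k$, then $N$ has an ordering of cost at most
$(1+\ep)k$.

The benefit of the extended nets is that many walks can be combined without
adding up their costs. For a parameter $\lambda$ fixed below, a
\termdef{certificate} for a node $v$ is a walk from $\emptyset$ to a set
$X\ni v$ with $t(X)\le\lambda$.

\begin{lemma}\label{lem:cover}
Let $J\subseteq N$ and $w\ge0$. Given a certificate of cost at most $w$ for
each node of $J$, we can construct a walk from $\emptyset$ to $J$ of cost at
most $w+2t(J)+2\lambda d$. Its length is at most the total length of the
certificates.
\end{lemma}

\begin{proof}
Suppose that $J$ lies in the subtree of a node $v$, and that this subtree has
at most $r$ levels. By induction on $r$, we construct a walk on which the
nets not cut by $J$ contribute at most $w+2\lambda r$.

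Let $X$ be the last set of the certificate of $v$ if $v\in J$, and let
$X=\emptyset$ otherwise. The set $J'=J\setminus X$ does not contain $v$, so
it splits into sets $J_1,\dots,J_p$ in the subtrees of the children of $v$. A
net cut by $J_i$ either lies within the subtree of that child or contains
$v$. In both cases it is cut by $J'$, and hence by $J$ or by $X$.

First add $J_1,\dots,J_p$ one after the other, using the walks given by
induction. If $v\in J$, continue with the sets $J'\cup(J\cap P)$, where $P$
runs through the certificate of $v$. The nets cut by neither $J$ nor $X$
contribute at most $w+2\lambda(r-1)$ in the first phase, and at most $w$ in
the second. The nets cut by $X$ contribute at most $2\lambda$.
\end{proof}

\section{Cores and Parts}
\label{sec:core}

We now divide $N$ into a core and many weakly attached parts. We show that
cheap sets intersect the core in few ways, and that sets which agree on the
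core can be combined almost as if they were points of a convex body.

\subsection{Parameters}

Let $k$ be a given upper bound on the width of $H$. The accuracy of the
algorithm is governed by
\[
\lambda=\frac{\ep k}{10d^2},\qquad \Lambda=\frac{\rho\lambda}{2},\qquad
\delta=\frac{\ep^2\Lambda}{3d},\qquad \beta_j=(1+\ep)^j\Lambda\;.
\]
Let $L_0$ be the least integer with $\beta_{L_0-1}\ge3k$, and let
$q=2\lceil17/\ep^2\rceil^{L_0}+1$. Then $L_0=O(\ep^{-1}\log\log n)$, and so
\[
q=(\log n)^{O(\ep^{-1}\log\ep^{-1})}\;.
\]
Note that $q$ is at least each of $d$, $1/\rho$ and $L_0$. With a constant
$c_1=c_1(h)\ge1$ to be fixed in Lemma~\ref{lem:group}, we further set
\begin{gather*}
B=\frac{600qk^2}{\delta},\qquad B'=\frac{2q(q+1)B}{\rho},\qquad
\zeta=\frac{\delta}{8q},\\
D=\frac{\zeta^3}{(2c_1B')^2},\qquad
\nu=\frac{\rho D}{2q(q+1)(L_0+2)},\qquad \mu=\frac{\delta\nu}{8qB}\;.
\end{gather*}
Thus $2\mu\le\nu\le D\le\zeta\le\delta/8$ and $B\ge6k$. The ratio of each of
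these six numbers to $k$ does not depend on $k$, and lies between $q^{-O(1)}$
and $q^{O(1)}$. Hence there is an integer $k_0=q^{O(1)}$ such that
\begin{equation}
\mu\ge2c \qquad\text{and}\qquad c_1B'/D\le\zeta/2 \label{eq:large}
\end{equation}
whenever $k\ge k_0$. We assume that $k\ge k_0$. Smaller widths will be
computed exactly.

\subsection{Traces and Groups}

The \termdef{core} of a node $v$ is the smallest set $M\subseteq N$ that
contains the path from the root to $v$, and contains every node $C$ with
$|\partial C|>\mu$ whose parent is in $M$. Fix a core $M$. The
\termdef{trace} of a set $S$ is $S\cap M$.

The \termdef{parts} are the node sets of the components of $T-M$. Each part
$Y$ is the full subtree of a node $C$ with $|\partial C|\le\mu$. A net that
meets $Y$ is either contained in $Y$, or it belongs to $\partial C$ and meets
$M$. Let $F_Y(S)$ be the contribution to $F(S)$ of the nets contained in $Y$.
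A change of $S$ inside $Y$ alters the total contribution of all other nets by
at most $2\mu$. We call $S$ \termdef{$r$-tame} if $F_Y(S)\le r\nu$ for every
part $Y$.

\begin{lemma}\label{lem:trace}
In time $2^{q^{O(1)}}$ we can produce a list that includes the traces of all
sets of cost at most $6k$.
\end{lemma}

\begin{proof}
The trace of $S$ is determined by the side of the root and by the nodes
$C\in M$ that $S$ separates from their parents. For such a node, $S$ cuts all
nets of $\partial C$. Suppose that one level of $T$ has $r$ such nodes
outside the path to $v$. Lemma~\ref{lem:sparse} gives $r\mu\le c(r+t(S))$. By
(\ref{eq:large}), $r\le2c\,t(S)/\mu\le12ck/(\rho\mu)$. So there are
$q^{O(1)}$ such nodes in all, and we can enumerate the possibilities.
\end{proof}

\begin{lemma}\label{lem:group}
Consider at most $q(q+1)$ sets, each $(L_0+2)$-tame and of cost at most $2B$.
Let $Z$ be the set of nets cut by at least one of them. Then each part meets
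at most $D$ nets of $Z$. In polynomial time we can find $Z_0\subseteq Z$ with
$|Z_0|\le\zeta$, and a partition of the parts into \termdef{groups}, such
that each net of $Z\setminus Z_0$ meets at most one group, and each group
meets at most $\zeta$ nets of $Z\setminus Z_0$.
\end{lemma}

\begin{proof}
We have $|Z|\le B'$, and a part meets at most
$\mu+q(q+1)(L_0+2)\nu/\rho\le D$ nets of $Z$. Consider the bipartite graph
that joins each part to the nets of $Z$ that it meets. It is
$K_h$-minor-free: it arises from the incidence graph by contracting the
connected set at the root of each part, deleting vertices, and adding pendant
vertices for the nets contained in parts.

Keep only one part for each neighborhood in this graph. Then $O(B')$ parts
remain, by a standard argument (see \cite{FOT10}). Namely, as long as some
part has two nonadjacent neighbors, replace it by an edge between them. By
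(R1) this happens at most $c|Z|$ times. The neighborhoods of the other parts
are distinct cliques in a $2c$-degenerate graph on $Z$, and there are at most
$1+4^c|Z|$ such cliques.

The reduced bipartite graph thus has $O(B')$ vertices and edges. Put its
$O(B'/D)$ nets of degree greater than $D$ into $Z_0$, and delete them. Apply
(R3) recursively until every component has at most $\zeta$ vertices, and put
into $Z_0$ the net at the end of each removed edge. Splitting a component of
size $p>\zeta$ removes $O(\sqrt{D/p})$ edges per vertex, and sizes at least
halve. So, for a suitable $c_1$,
\[
|Z_0|\le c_1B'/D+c_1B'\sqrt{D/\zeta}\le\zeta\;.
\]
Restoring the discarded parts creates no new connection between nets of
$Z\setminus Z_0$. The groups are given by the components that remain when
$Z_0$ is deleted from the full bipartite graph.
\end{proof}

Suppose that some of the sets in Lemma~\ref{lem:group} have the same trace. A
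\termdef{mixture} of them is a set with this trace that agrees on each part
with one of them. A mixture cuts only nets of $Z$. This is clear for nets
contained in a part. Any other net contains a node of $M$, and if it is not
in $Z$, then it lies entirely on the side of that node in all of the mixed
sets. Consequently:
\begin{enumerate}
\item[($*$)] The contribution of $Z\setminus Z_0$ to the cost of a mixture is
a constant plus one term for each group. This term lies in $[0,2\zeta]$ and
depends only on the choices made within the group. All other nets together
contribute at most $2\zeta$.
\end{enumerate}

\subsection{Mixing Cuts}

Our first use of ($*$) is to move between two sets with the same trace.

\begin{lemma}\label{lem:jump}
Let $S,S'$ be $(L_0+2)$-tame sets of cost at most $6k$ with the same trace,
and let $w\ge0$. Given a certificate of cost at most $w$ for each node of
$S\sd S'$, we can construct a walk from $S$ to $S'$ of cost at most
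\[
\max\{F(S),F(S')\}+w+\delta+2\lambda d\;.
\]
Its length is at most the total length of the certificates.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:group} to $S$ and $S'$. Switch the groups from $S$ to
$S'$, starting with those whose term in ($*$) decreases. Within a group,
switch one part at a time. Every mixture that occurs has cost at most
$\max\{F(S),F(S')\}+4\zeta$.

To switch a part $Y$, let $J=(S\sd S')\cap Y$. This is the symmetric
difference of two mixtures, so it cuts only nets of $Z$ that meet $Y$. Hence
$t(J)\le D$. Take the symmetric difference of the current mixture with each
set on the walk to $J$ given by Lemma~\ref{lem:cover}. This adds at most
$w+2D+2\lambda d$ to the cost, and $4\zeta+2D\le\delta$.
\end{proof}

Our second use is to find $q$ related cuts, each within its own budget. A
\termdef{specification} consists of an \termdef{anchor} $S\subseteq N$, traces
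$\sigma_1,\dots,\sigma_q\subseteq M$, budgets $b_1,\dots,b_q\le6k$, and
subsets $W$ and $W_{i,i'}$ of $N\setminus M$, for $i,i'\in[q]$. A tuple
$(R_1,\dots,R_q)$ is \termdef{legal} if each $R_i$ has trace $\sigma_i$,
agrees with $S$ on $W$, and agrees with each $R_{i'}$ on $W_{i,i'}$. These
conditions constrain each node separately.

\begin{lemma}\label{lem:spec}
There is an algorithm, polynomial in $n$ and $q$, that takes a specification
with an $r$-tame anchor, $r\le L_0+1$, and either fails or returns a legal
tuple of $(r+1)$-tame sets with $F(R_i)\le b_i+\delta$ for all $i$. It does
not fail if some legal tuple has $F(R_i)\le b_i$ for all $i$.
\end{lemma}

\begin{proof}
Use variables $x_i(v)\in[0,1]$, with the linear equations that express
legality and the constraints
\[
\sum_{e\in E}\Big(\max_{v,v'\in e}(x_i(v)-x_i(v'))
+\rho\max_{v,v'\in\hat e}(x_i(v)-x_i(v'))\Big)\le b_i \qquad (i\in[q]).
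\]
This is a linear program, and we fail if it is infeasible. Otherwise, for $u$
uniform in $(0,1)$, the sets $R_i=\{v:x_i(v)>u\}$ form a legal tuple, and the
expected cost of $R_i$ is the left-hand side above. This distribution has at
most $q|N|+1$ tuples in its support. We modify it in three stages.

First, by Carath\'eodory's theorem, reduce the support to at most $q+1$
tuples without changing the $q$ expected costs. Then drop the tuples of
probability less than $\delta/(100qk)$, and normalize. We have dropped
probability at most $\delta/(50k)$, so each expected cost grows by at most
$\delta/4$. Every remaining set has cost at most $6k\cdot100qk/\delta=B$.

Second, for each part $Y$, use a minimum cut computation to find
$O_Y\subseteq Y$ that minimizes $F_Y$ among the sets that agree with $S$ on
$W\cap Y$. Then $F_Y(O_Y)\le F_Y(S)\le r\nu$. If a tuple has
$F_Y(R_i)>(r+1)\nu$ for some $i$, change all of its $q$ sets to $O_Y$ on $Y$.
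This preserves legality and increases no value of $F_Y$. It affects at most
$qB/\nu$ parts in each tuple, so each cost grows by at most
$2\mu qB/\nu=\delta/4$. All sets are now $(r+1)$-tame.

Third, apply Lemma~\ref{lem:group} to the sets of all the tuples. If we
choose one tuple for each group, and use it on the parts of that group, we
obtain a legal tuple of $(r+1)$-tame mixtures. Consider the linear system
that asks for a distribution on the tuples for each group, such that for each
$i$ the expected sum of the terms in ($*$) has its present value. It is
feasible, since all groups can use the present distribution. It has one
equation for each group and $q$ more. So in a basic feasible solution, all
but at most $q$ groups use a single tuple. Choose any tuple for each of the
other groups. By ($*$), each resulting cost exceeds the expected one by at
most $2\zeta q+2\zeta\le\delta/2$.
\end{proof}

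\section{Schedules}
\label{sec:sched}

This section contains the central argument. We study sequences of sets in
which many nodes outside the core may move at once, provided that the current
cost is low enough for them. We show that any such sequence can be imitated
within a family of $2^{q^{O(1)}}$ sets that we can compute.

Fix a core $M$, an integer $L\in[L_0]$, and sets
\[
N\setminus M\supseteq U_0\supseteq U_1\supseteq\dots\supseteq U_L=\emptyset\;.
\]
Let $W_j=N\setminus(M\cup U_j)$. Informally, at cost $\beta_j$ the nodes of
$U_j$ are free to move and those of $W_j$ are frozen.

A pair $(S,S')$ is a \termdef{step of level} $j<L$ if $S\sd S'\subseteq U_j$.
It is a step of level $L$ if $S'$ is obtained by adding one node of $M$ to
$S$. A \termdef{schedule} is a sequence $S_0,\dots,S_m$, with $m\ge0$, in
which each consecutive pair is a step of a specified level. It is a
\termdef{$(j,g)$-schedule} if
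\begin{itemize}
\item all of its steps have level at least $j$;
\item both sets of each step of level $i$ cost at most $\beta_i+g$; and
\item $S_0$ and $S_m$ cost at most $\beta_j+g$.
\end{itemize}
Traces can only grow along a schedule, and all sets of a $(j,g)$-schedule
agree on $W_j$. We will use that $\delta\le\ep^2\beta_0$ and
$(1+4\ep)\beta_L\le(1+4\ep)(1+\ep)^2\cdot3k\le6k$.

\subsection{Drift}
\label{ssec:drift}

We want to change the frozen nodes of a schedule while examining only a few
of its sets. For this we measure how much the price of such a change can vary
as the trace grows. For $\sigma\subseteq M$ and $A\subseteq W_j$, let
\[
\psi_j(\sigma,A)=\min\{F(S): S\cap M=\sigma,\ S\cap W_j=A\}\;.
\]
For $\sigma\subseteq\sigma'$, let
$\varphi(A)=\psi_j(\sigma,A)-\psi_j(\sigma',A)$, and define the
\termdef{drift}
\[
\dr_j(\sigma,\sigma')=\varphi(W_j)-\varphi(\emptyset)\;.
\]
By its definition, drift is additive along a chain of traces.

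\begin{lemma}\label{lem:drift}
The function $\varphi$ is nondecreasing under inclusion, so drift is
nonnegative. If $S$ and $S'$ agree on $W_j$ and have traces
$\sigma\subseteq\sigma'$, then $\dr_j(\sigma,\sigma')\le2(F(S)+F(S'))$.
\end{lemma}

\begin{proof}
Let $A\subseteq A'$. Submodularity, applied to minimizers for $(\sigma,A')$
and $(\sigma',A)$, gives
\[
\psi_j(\sigma,A')+\psi_j(\sigma',A)\ge\psi_j(\sigma,A)+\psi_j(\sigma',A')\;,
\]
that is, $\varphi(A')\ge\varphi(A)$. Next, taking the symmetric difference
with $S\sd S'$ exchanges the traces $\sigma$ and $\sigma'$, and changes
nothing on $W_j$. Hence $|\varphi(A)|\le F(S\sd S')\le F(S)+F(S')$ for every
$A$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $S_0,\dots,S_m$ be a schedule with all levels at least $j$, with first
trace $\sigma$ and last trace $\sigma'$, and let $A=S_0\cap W_j$. For every
$A'\subseteq W_j$ there is a schedule $S'_0,\dots,S'_m$, with the same levels
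and the same traces, such that for all $p\in[m]_0$ we have $S'_p\cap W_j=A'$
and
\[
F(S'_p)\le F(S_p)+\dr_j(\sigma,\sigma')+\psi_j(\sigma',A')-\psi_j(\sigma',A)\;.
\]
\end{lemma}

\begin{proof}
Let $P$ be a minimizer for $(\sigma,A\cup A')$, let $Q$ be a minimizer for
$(\sigma',A')$, and put
\[
S'_p=(S_p\cup P)\cap Q\;.
\]
This set has the trace of $S_p$ and intersects $W_j$ in $A'$. Also
$S'_{p-1}\sd S'_p\subseteq S_{p-1}\sd S_p$, so each step keeps its level.

The set $S_p\cap P$ has trace $\sigma$ and intersects $W_j$ in $A$. The set
$S_p\cup P\cup Q$ has trace $\sigma'$ and intersects $W_j$ in $A\cup A'$.
Submodularity therefore gives
\begin{align*}
F(S_p\cup P)&\le F(S_p)+\psi_j(\sigma,A\cup A')-\psi_j(\sigma,A)\;,\\
F(S'_p)&\le F(S_p\cup P)+\psi_j(\sigma',A')-\psi_j(\sigma',A\cup A')\;.
\end{align*}
Adding these inequalities, we get
\[
F(S'_p)\le F(S_p)+\varphi(A\cup A')-\varphi(A)
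+\psi_j(\sigma',A')-\psi_j(\sigma',A)\;.
\]
By Lemma~\ref{lem:drift},
$\varphi(A\cup A')-\varphi(A)\le\dr_j(\sigma,\sigma')$.
\end{proof}

A $(j,g)$-schedule is \termdef{quiet} if its first and last traces satisfy
$\dr_j(\sigma,\sigma')\le\ep^2\beta_j$. The next lemma divides a schedule
into few segments. The number of segments grows by only a constant factor for
each level, which is what keeps $q$ polylogarithmic.

\begin{lemma}\label{lem:segments}
Let $j\in[L]$ and $g\le\beta_j$. Every $(j,g)$-schedule can be divided into
at most $\lceil17/\ep^2\rceil^{L+1-j}$ consecutive segments, each of which is
a single step or a quiet $(i,g)$-schedule for some $i$ with $j\le i\le L$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. Call a position of the schedule \emph{low}
if it is the first, the last, or an end of a step of level $j$. The stretch
between any two low positions is a $(j,g)$-schedule. The stretch between two
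consecutive low positions, which we call a \emph{gap}, is a single step or a
$(j+1,g)$-schedule. If $j=L$, every gap is a single step.

Starting from the first position, take the longest stretch that ends at a low
position and is a quiet $(j,g)$-schedule. It may have no steps. Then take the
following gap, if there is one, and repeat. A quiet stretch and the following
gap together have drift greater than $\ep^2\beta_j$. By
Lemma~\ref{lem:drift}, the total drift is at most $4(\beta_j+g)\le8\beta_j$.
So we take at most $8/\ep^2$ gaps and at most $8/\ep^2+1$ quiet stretches. We
finish by applying induction to the gaps taken that are not single steps.
\end{proof}

\subsection{Construction of the State Graph}

Let $\fam_0=\{\emptyset\}$. Obtain $\fam_{r+1}$ by adding to $\fam_r$ all
sets that Lemma~\ref{lem:spec} returns on specifications of the following
form:
\begin{itemize}
\item the anchor belongs to $\fam_r$;
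\item the traces come from the list of Lemma~\ref{lem:trace};
\item the budgets are at most $6k$ and have the form $x+\rho y$ with
$x,y\in[n]_0$; and
\item each of the sets $W$ and $W_{i,i'}$ is one of $W_0,\dots,W_L$.
\end{itemize}
The members of $\fam_r$ are $r$-tame. The \termdef{state graph} $\Gamma$ has
vertex set $\fam_{L+2}$. Two sets are adjacent if, for some $j$, they form a
step of level $j$ in some order and both cost at most $(1+4\ep)\beta_j$.
There are $2^{q^{O(1)}}$ specifications for each anchor, so $\Gamma$ can be
built in time $2^{q^{O(1)}}$.

\begin{lemma}\label{lem:imitate}
Let $j\in[L]_0$ and let $S_0,\dots,S_m$ be a $(j,3\ep\beta_j)$-schedule. Let
$S,S'\in\fam_{j+1}$ cost at most $(1+3\ep)\beta_j$, and suppose that
$S\sd S_0\subseteq U_j$ and $S'\sd S_m\subseteq U_j$. Then $S$ and $S'$ are
connected in $\Gamma$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. Let $g=3\ep\beta_j$. Deleting the steps of
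level $j$ breaks the schedule into \emph{runs}. If $j=L$, each run is a
single set. Otherwise each run is a $(j+1,g)$-schedule, and we divide it into
segments by Lemma~\ref{lem:segments}.

Fix a run. List the ends of its segments, or its only set if it has no steps.
For each segment that is a quiet $(i,g)$-schedule, also list a cheapest set
that agrees on $M\cup W_i$ with the last set of the segment. The list has at
most $q$ entries, and we pad it by repetition. Every entry costs at most $6k$
and agrees with $S$ on $W_j$.

Form the specification with anchor $S$, with $W=W_j$, and with the traces and
costs of the entries as its traces and budgets. For each pair of entries,
require agreement on the largest of $W_j,\dots,W_L$ on which they agree. The
list itself is legal and meets the budgets. So Lemma~\ref{lem:spec} provides,
for each entry $R$, a \emph{substitute} $\tilde R\in\fam_{j+2}$. It has the
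trace of $R$, costs at most $F(R)+\delta$, and agrees with $S$ on $W_j$.
Whenever two entries agree on some $W_i$, so do their substitutes.

We claim that $\tilde R$ and $\tilde R'$ are connected in $\Gamma$ whenever
$R$ and $R'$ are the ends of a segment. There are two cases.
\begin{enumerate}
\item The segment is a single step of level $i>j$. Then $\tilde R$ and
$\tilde R'$ agree on $W_i$ and have the traces of $R$ and $R'$, so they also
form a step of level $i$. They cost at most
$\beta_i+g+\delta\le(1+4\ep)\beta_i$, and are therefore equal or adjacent.

\item The segment is a quiet $(i,g)$-schedule with $i>j$. Let $\sigma'$ be
its last trace, let $A=R\cap W_i$, and let
$A'=\tilde R\cap W_i=\tilde R'\cap W_i$. The substitute of the cheapest set
listed for this segment shows that
$\psi_i(\sigma',A')\le\psi_i(\sigma',A)+\delta$. So Lemma~\ref{lem:transfer}
replaces $A$ by $A'$ while raising each cost by at most
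$\ep^2\beta_i+\delta\le2\ep^2\beta_i$. Since
\[
g+2\ep^2\beta_i\le\frac{3\ep\beta_i}{1+\ep}+2\ep^2\beta_i\le3\ep\beta_i\;,
\]
the result is an $(i,3\ep\beta_i)$-schedule. Its ends differ from $\tilde R$
and $\tilde R'$ only on $U_i$. These two substitutes belong to
$\fam_{j+2}\subseteq\fam_{i+1}$, and they cost at most
$\beta_i+g+\delta\le(1+3\ep)\beta_i$. They are connected by induction.
\end{enumerate}

It remains to join the runs. The substitutes of the ends of all runs cost at
most $\beta_j+g+\delta\le(1+4\ep)\beta_j$, and they agree with $S$ and $S'$
on $W_j$. Hence the substitutes of the two sets of a deleted step are equal
or adjacent. The same holds for $S$ and the substitute of $S_0$, and for $S'$
and the substitute of $S_m$.
\end{proof}

\begin{lemma}\label{lem:path}
If there is a $(0,0)$-schedule from $\emptyset$ to $X$, then $\emptyset$ is
connected in $\Gamma$ to a set $X'$ that has the trace of $X$ and costs at
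most $2\Lambda$.
\end{lemma}

\begin{proof}
We have $X\cap W_0=\emptyset$ and $F(X)\le\Lambda$. Apply
Lemma~\ref{lem:spec} with anchor $\emptyset$, all traces equal to $X\cap M$,
all budgets equal to $F(X)$, and all agreement sets equal to $W_0$. We obtain
$X'\in\fam_1$ with $X'\sd X\subseteq U_0$ and
$F(X')\le\Lambda+\delta\le(1+3\ep)\beta_0$. Now apply
Lemma~\ref{lem:imitate} with $j=0$.
\end{proof}

\section{From Schedules to Layouts}
\label{sec:main}

We now assemble the algorithm. We first treat hypergraphs, and then derive
the results for cutwidth and for pathwidth.

\subsection{Computing Certificates}

The algorithm works in $d$ rounds, and stores for each node the cheapest
certificate found so far. Let $\hgt_i(v)$ be the cost of the certificate of
$v$ after round $i$, or $\infty$ if there is none. Initially there are no
certificates. Let $\theta=(1+4\ep)(1+\ep)^2<2$ and $\xi=8\lambda d$.

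In round $i$ we do the following for the core $M$ of every node, and for
every number $s\le2k+\Lambda$ of the form $x+\rho y$ with $x,y\in[n]_0$.
\begin{enumerate}
\item Let $s'=s+4\Lambda\le3k$, and let $L$ be the least integer with
$\beta_{L-1}\ge s'$. Put $U_L=\emptyset$ and, for $0\le j<L$,
\[
w_j=\theta\Big(s'+\Lambda-\frac{\beta_j}{1+\ep}\Big)+(i-1)\xi\;,\qquad
U_j=\{v\in N\setminus M:\hgt_{i-1}(v)\le w_j\}\;.
\]
\item Build the state graph $\Gamma$ for these sets.
\item For each $X'$ that is connected to $\emptyset$ in $\Gamma$ and costs at
most $2\Lambda$, take a shortest path from $\emptyset$ to $X'$. Expand its
steps of level less than $L$ into walks by Lemma~\ref{lem:jump}. Since
$t(X')\le2\Lambda/\rho=\lambda$, the result is a certificate for every node
of $X'$.
\end{enumerate}

\begin{lemma}\label{lem:sound}
The certificates produced in round $i$ for the value $s$ have cost at most
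$\theta s+i\xi$.
\end{lemma}

\begin{proof}
We have $L\ge2$ and $\beta_{L-2}<s'$, so all $w_j$ are nonnegative. The sets
of a step of level $L$ cost at most $(1+4\ep)\beta_L\le\theta s'$. The walk
for a step of level $j<L$ costs at most
\[
(1+4\ep)\beta_j+w_j+\delta+2\lambda d
\le\theta(s+5\Lambda)+(i-1)\xi+\delta+2\lambda d\;.
\]
Both bounds are at most $\theta s+i\xi$, because
$5\theta\Lambda+\delta\le11\Lambda\le6\lambda$.
\end{proof}

We next show that each round doubles the size of the sets whose nodes have
good certificates. Let $\Lambda_i=\Lambda-2i\delta$, and note that
$\Lambda_i\ge\delta$ for $i\le d$.

\begin{lemma}\label{lem:complete}
Let $i\in[d]_0$. Suppose that $X\subseteq N$ satisfies $|X|<2^i$ and
$F(X)\le\Lambda_i$, and has an ordering of cost $s\le2k+\Lambda_i$. Then
$\hgt_i(v)\le\theta s+i\xi$ for all $v\in X$.
\end{lemma}

\begin{proof}
We use induction on $i$. We may assume that $X\ne\emptyset$, and hence
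$i\ge1$. The nodes whose subtrees contain more than half of $X$ form a path
from the root. Let $M$ be the core of its last node. Every part then contains
at most half of $X$. We consider the iteration of round $i$ for $M$ and $s$,
and we turn the prefixes $X_0,\dots,X_m$ of the given ordering into a
$(0,0)$-schedule.

\emph{Blocks.} A time $p\in[m]_0$ is a \emph{rest} of the part $Y$ if
$F_Y(X_p)\le\delta$ or $p=m$. In particular, $0$ is a rest. For consecutive
rests $p'<p''$ of $Y$, we call $J=(X_{p''}\setminus X_{p'})\cap Y$ a
\emph{block} if it is nonempty. The blocks partition $X\setminus M$. Let
$\pi_J$ be the maximum of $F_Y(X_p)$ for $p'\le p\le p''$. In this range
$F_Y(X_p)$ changes only when a node of $J$ is added. So we can choose a time
$p_J$ at which a node of $J$ is added, such that $\pi_J$ is attained at
$p_J-1$ or at $p_J$.

The given ordering induces an ordering of $J$, whose prefixes are the sets
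$(X_p\setminus X_{p'})\cap Y$. Such a set costs at most
$F_Y(X_p)+F_Y(X_{p'})+2\mu\le F_Y(X_p)+2\delta$. Thus the cost $s_J$ of this
ordering, and the cost of $J$ itself, satisfy
\begin{equation}
s_J\le\pi_J+2\delta\le2k+\Lambda_{i-1}\;,\qquad
F(J)\le\Lambda_i+2\delta=\Lambda_{i-1}\;. \label{eq:block}
\end{equation}
As $|J|<2^{i-1}$, induction gives
\begin{equation}
\hgt_{i-1}(v)\le\theta s_J+(i-1)\xi \qquad\text{for all } v\in J.
\label{eq:ih}
\end{equation}

\emph{Adding each block at once.} Let $S_p$ consist of $X_p\cap M$ and all
blocks $J$ with $p_J\le p$. If $p$ is a rest of $Y$, then $S_p$ agrees with
$X_p$ on $Y$. Otherwise it agrees on $Y$ with the prefix at the preceding or
the following rest. In all cases,
\[
F_Y(S_p)\le\min\{F_Y(X_p),\delta\}+F_Y(X)\;.
\]
At most $3k/\delta$ parts are not at rest at time $p$. So the contribution of
the nets not contained in any part grows by at most
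$6k\mu/\delta\le\nu\le\delta$. Since $\sum_YF_Y(X)\le\Lambda$, we obtain
\begin{equation}
F(S_p)\le s+\delta+\Lambda-\sum_Y\max\{0,F_Y(X_p)-\delta\}\;. \label{eq:sp}
\end{equation}
After repetitions are removed, each step of $S_0,\dots,S_m$ adds one node of
$M$ or one block.

\emph{Levels.} By (\ref{eq:sp}), all sets $S_p$ cost at most
$s'\le\beta_{L-1}$. We give level $L$ to the steps that add a node of $M$.
Consider a step that adds a block $J$, and let $b$ be the larger cost of its
two sets. By (\ref{eq:sp}) and the choice of $p_J$, one of them costs at most
$s+2\delta+\Lambda-\pi_J$. The other costs at most $F(J)\le\Lambda$ more.
Together with (\ref{eq:block}), this gives
\[
b+s_J\le s+4\delta+2\Lambda\le s'\;.
\]
Let $j\ge0$ be least with $b\le\beta_j$. Then $j<L$ and
$b\ge\beta_j/(1+\ep)-\Lambda$. Hence $s_J\le s'+\Lambda-\beta_j/(1+\ep)$, and
(\ref{eq:ih}) shows that $J\subseteq U_j$. We give level $j$ to this step.

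We have obtained a $(0,0)$-schedule from $\emptyset$ to $X$. By
Lemmas~\ref{lem:path} and~\ref{lem:sound}, the nodes of $X\cap M$ receive
certificates of cost at most $\theta s+i\xi$. The other nodes of $X$ belong
to $U_0$, so they already have certificates of cost at most
$w_0\le\theta s+i\xi$.
\end{proof}

These lemmas give the result for hypergraphs.

\begin{theorem}\label{thm:hyper}
Let $H$ be a hypergraph whose incidence graph is connected and
$K_h$-minor-free, and let $k\ge k_0$. There is a deterministic algorithm that
runs in time $2^{q^{O(1)}}$ and, if $H$ has width at most $k$, returns an
ordering of width at most $(1+10\ep)k$.
\end{theorem}

\begin{proof}
We have $|N|<2^d$ and $F(N)=t(N)=0$, and $N$ has an ordering of cost at most
$(1+\ep)k$ by Lemma~\ref{lem:extend}. By Lemma~\ref{lem:complete}, after
round $d$ every node has a certificate of cost at most
$\theta(1+\ep)k+8\lambda d^2$. Lemma~\ref{lem:cover} then gives a walk from
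$\emptyset$ to $N$ of cost at most
\[
\theta(1+\ep)k+10\lambda d^2=(1+4\ep)(1+\ep)^3k+\ep k\le(1+10\ep)k\;.
\]
We intersect its sets with $V$ and apply Lemma~\ref{lem:mono}.

Each round builds polynomially many state graphs, and multiplies the maximum
length of a certificate by at most $2^{q^{O(1)}}$. There are $d\le q$ rounds,
so the total time is $2^{q^{O(1)}}$.
\end{proof}

If the width of $H$ is at least $k_0$, we can try all $k$ with
$k_0\le k\le n$ and keep the best ordering. Replacing $\ep$ by $\ep/10$, we
obtain ratio $1+\ep$ within the time bound~(\ref{eq:time}).

\subsection{Cutwidth}

\begin{theorem}\label{thm:cw}
For fixed $h$ and $\ep$, the cutwidth of a $K_h$-minor-free graph, with
parallel edges allowed, can be approximated within a factor $1+\ep$ by a
deterministic algorithm that runs in time~(\ref{eq:time}) and returns a
corresponding ordering.
\end{theorem}

\begin{proof}
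We treat each component separately. In a connected graph, a set of vertices is
determined by the edges that it cuts and the side of one vertex. We can
therefore list the $n^{O(k_0)}$ sets that cut at most $k_0$ edges. If the
cutwidth is at most $k_0$, a path search among these sets finds an optimal
ordering.

Otherwise we apply Theorem~\ref{thm:hyper}, with the vertices as points and
the edges as nets. The incidence graph is a subdivision of the input graph,
so it is $K_h$-minor-free for $h\ge4$.
\end{proof}

\subsection{Pathwidth}

Recall that a \termdef{path decomposition} of a graph $G$ is a sequence of
vertex sets, called bags, such that each edge is contained in a bag and each
vertex occurs in a nonempty interval of bags. The pathwidth $\mathbf{pw}(G)$
is one less than the least possible size of a largest bag.

Let $G$ be connected, with at least one edge. Define a hypergraph $H_G$ that
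has two points for each edge of $G$, and one net for each vertex $v$. The net
of $v$ consists of the points of all edges incident with $v$.

\begin{lemma}\label{lem:pw}
The width of $H_G$ is $\mathbf{pw}(G)+1$. An ordering of width $w$ yields, in
polynomial time, a path decomposition with bags of size at most $w$.
\end{lemma}

\begin{proof}
Given an ordering, let the $i$-th bag consist of the vertices whose nets are
cut by the $i$-th prefix. Each vertex occurs in an interval of bags. The
prefix that ends at the earlier point of an edge cuts the nets of both of its
ends, so the edge is contained in a bag.

Conversely, given a path decomposition, assign both points of each edge to a
bag that contains the edge, and sort the points by their bags. Suppose that a
prefix ends at a point of bag $i$ and cuts the net of $v$. Then $v$ occurs in
a bag of index at most $i$ and in a bag of index at least $i$. So $v$ belongs
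to bag $i$.
\end{proof}

\begin{theorem}\label{thm:pw}
For fixed $h$ and $\ep$, the pathwidth of a $K_h$-minor-free graph can be
approximated within a factor $1+\ep$ by a deterministic algorithm that runs
in time~(\ref{eq:time}) and returns a corresponding path decomposition.
\end{theorem}

\begin{proof}
We may assume that $G$ is connected. In time $2^{O(k_0^3)}n$, the algorithms
of Bodlaender and Kloks \cite{Bod96,BK96} either find an optimal path
decomposition or report that $\mathbf{pw}(G)>k_0$.

In the second case we apply Theorem~\ref{thm:hyper} to $H_G$. Its incidence
graph is obtained from $G$ by doubling every edge and subdividing both
copies, so it is $K_h$-minor-free for $h\ge4$. We compute an ordering within
a factor $1+\ep/2$ of the optimum. By Lemma~\ref{lem:pw}, it gives a path
decomposition of width at most
$(1+\ep/2)(\mathbf{pw}(G)+1)-1\le(1+\ep)\mathbf{pw}(G)$.
\end{proof}

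\section{Discussion}

Theorems~\ref{thm:cw} and~\ref{thm:pw} separate the proper minor-closed
classes sharply from the class of all graphs. Suppose that NP is not
contained in quasi-polynomial time. By Bonnet's theorem \cite{Bon26}, no
quasi-polynomial algorithm then achieves any constant ratio for pathwidth or
cutwidth on all graphs. On every other minor-closed class, every ratio
greater than one can be achieved. Ratio one is out of reach already for
planar graphs \cite{MS88}.

The excluded minor enters the proof in two ways. Its consequence for density,
(R1), limits the overlap between the boundaries of disjoint clusters, which
matters only when nets can be large. Its consequence for separators, (R3),
makes the parts almost independent in Lemma~\ref{lem:group}. The results on
drift in Section~\ref{ssec:drift} use neither, and they hold for the cut
function of any hypergraph.

\paragraph*{Open Problems}
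Our schemes do not run in polynomial time, and we do not know whether the
pathwidth or the cutwidth of planar graphs has a polynomial time
approximation scheme. The cluster tree and the $d$ rounds both force us to
work at accuracy $k/(\log n)^{O(1)}$, and both would have to be replaced. It
is also open whether the dependence on $\ep$ can be improved to give running
time $2^{(\ep^{-1}\log n)^{O(1)}}$.

\end{document}
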